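\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bg}{\mathbf g}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{conj}[lem]{Conjecture}

\title[The Bass--Quillen conjecture and toric singularities]
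{On the generalized Bass--Quillen conjecture\\ for rings with toric singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a log regular ring in the sense of K. Kato, of arbitrary dimension and ramification, and let $G$ be a strictly isotropic reductive group over $A$. We show that Zariski-locally trivial principal $G$-bundles over $A[x_1,\ldots,x_n]$ come from $A$. Thus the generalized Bass--Quillen conjecture holds for all regular rings and remains true in the presence of toric singularities. For reduced rings glued from log regular strata, it holds if and only if the ring is seminormal.
\end{abstract}

\maketitle

\section{Introduction}

H. Bass~\cite[Problem IX]{Ba} asked whether finitely generated projective modules over a polynomial ring with regular coefficients always come from the ring of coefficients. Since~\cite{Q} this has been known as the Bass--Quillen conjecture; its history is told in~\cite{La}. It is the case $G=GL_m$ of the following statement.

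\begin{conj}\label{conj}(generalized Bass--Quillen conjecture)
If $G$ is a strictly isotropic reductive group over a regular ring $A$, then Zariski-locally trivial $G$-torsors over $A[x_1,\ldots,x_n]$ are extended from $A$.
\end{conj}

Strict (or total) isotropy means that, Zariski locally, $G$ has a parabolic subgroup containing no simple factor of any geometric fibre of $G$. For $GL_m$ the classical cases are dimension $\le2$, unramified rings, and dimension $3$ with $6$ invertible, see~\cite{La}. Y. Li~\cite{Li} recently removed the last restriction for $n=1$. For general $G$, the conjecture was proved over rings containing a field in~\cite{St22}, for constant groups on smooth algebras over valuation rings in~\cite{GL}, and over rings geometrically regular over a Dedekind ring in~\cite[Theorem 1.16]{Liu}. For ramified rings the closest result is that of A. Stavrova~\cite{St25}, which requires $\dim A\le2$ and $G^{der}$ split. On the other hand, regularity is not necessary: J. Gubeladze~\cite{Gu} and T. Vorst~\cite{Vo} proved extension theorems for projective modules over seminormal monoid algebras and over discrete Hodge algebras.

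We treat a class of singular rings, with no restriction on the dimension, the ramification or the isotropic group. Let $P_\sigma$ be the monoid of lattice points in the dual of a strongly convex rational polyhedral cone $\sigma$. A Noetherian $\ZZ[P_\sigma]$-algebra $A$ is \emph{transversal} if, for every torus orbit $\Spec\Lambda\subset\Spec\ZZ[P_\sigma]$, the ring $A\otimes_{\ZZ[P_\sigma]}\Lambda$ is regular and the higher Tor groups vanish. The \emph{boundary} of $\Spec A$ is the preimage of the complement of the open orbit. A Noetherian ring is \emph{log regular} if \'etale locally it is transversal for some $\sigma$. This is Kato's notion, see~\cite[6.1, 7.1]{Ka}. Regular rings correspond to $\sigma=0$. Other examples are semistable and log smooth algebras over discrete valuation rings, and
$$
\ZZ_p[[x,y,z,w]]/(xy-zw,\ p-f)\qquad\text{for any }f\in(x,y,z,w).
$$

More generally, a Noetherian ring $A$ is \emph{toroidal} if \'etale locally there are reduced closed subschemes $\emptyset=Z_0\subset\ldots\subset Z_l=\Spec A_{red}$ and finite morphisms $\Spec A_j\to Z_j$, invertible over $Z_j\setminus Z_{j-1}$, such that $A_j$ is transversal and its boundary is the preimage of $Z_{j-1}$. Filtering by orbit closures, one sees that this class includes quotients of transversal rings by monomial ideals, and all affine monoid algebras over log regular rings.

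\begin{thm}\label{thm:main}
Let $A$ be a log regular ring or, more generally, a seminormal toroidal ring. For every strictly isotropic reductive group $G$ over $A$ and every $n\ge1$, the map
$$
H^1_{Zar}(A[x_1,\ldots,x_n],G)\xrightarrow{x_1=\ldots=x_n=0}H^1_{Zar}(A,G)
$$
is bijective.
\end{thm}

For reduced rings seminormality is necessary, already when $G=GL_1$~\cite{Sw}. We deduce Theorem~\ref{thm:main} from a criterion that does not assume Zariski-local triviality.

\begin{thm}\label{thm:fibres}
Let $A$ and $G$ be as in Theorem~\ref{thm:main}, and let $E$ be a $G$-torsor over $A[x_1,\ldots,x_n]$ that is trivial at $x_1=\ldots=x_n=0$.
\begin{enumerate}
\item[(i)] If $E$ is trivial over $k(\fp)^{sep}[x_1,\ldots,x_n]$ for all $\fp\in\Spec A$, then $E$ is trivial.
\item[(ii)] If $A$ is a log regular domain with fraction field of characteristic $0$, then $E$ is always trivial.
\end{enumerate}
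\end{thm}

We do not determine all Noetherian rings for which Theorem~\ref{thm:main} holds, and we make no claim about the Grothendieck--Serre and Nisnevich conjectures.

The proof lifts torsors to smooth $\ZZ$-algebras. The affine building supplies such lifts over valuation rings. Theorem~\ref{thm:van}, which replaces resolution of singularities, carries them over to regular rings, and cutting cones by hyperplanes then reaches toric singularities. The comparison of a left Kan extension with its cdh sheafification is modelled on~\cite{EM}. Section~\ref{sec:van} combines almost mathematics with the key polynomials of MacLane and Vaqui\'e~\cite{Va}. Lemma~\ref{lem:cutexact} is a variant of Gubeladze's pyramidal descent.

\section{Preliminaries}

We write $\bx$, $\by$, $\bg$ for strings of variables. If $E$ is a torsor over $A[t]$ and $\varphi$ is an element of an $A$-algebra, then $E(\varphi)$ is the pullback of $E$ along $t\mapsto\varphi$. We freely use Milnor patching, formal patching~\cite[Lemma 2.2.11]{BC}, and Quillen's local-global principle~\cite[Corollary 5.1.5]{C}. By~\cite{RR}, torsors under reductive groups on the affine line over a field of characteristic $0$ are extended.

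\begin{thm}\label{thm:GL}\cite[Theorem 1.8]{GL}
Let $D$ be $\ZZ$ or a valuation ring, $G$ a strictly isotropic reductive $D$-group, and $S$ a smooth $D$-algebra. Then generically trivial $G$-torsors over $S[\bx]$ are extended from $S$.
\end{thm}

\begin{thm}\label{thm:CF}\cite[Theorem 4.2]{CF}
Let $G$ be a strictly isotropic reductive group over a ring $B$. A $G$-torsor over $\PP^1_B$ that is trivial at infinity is trivial over $\mathbb A^1_B$.
\end{thm}

The next lemma reduces our problem to split groups. Its use of dilation follows~\cite{Q} and~\cite{Liu}.

\begin{lem}\label{lem:etale}
Let $G$ be a strictly isotropic reductive group over a Noetherian local ring $A$. A $G$-torsor $E$ over $A[t]$ that is trivial at $t=0$ and over $A^{sh}[t]$ is trivial.
\end{lem}
\begin{proof}
Put $C=A[s]$. The torsor has a section $\tau$ over $A'[t]$ for a standard \'etale algebra $A'=C_g/(f)$ with $f$ monic and with nonempty closed fibre. The $f$-adic completion $\hat C$ of $C_g$ is an $A'$-algebra. Use $\tau$ to patch $E(t_0+t/f)$ with the trivial torsor over $\hat C[t_0,t]$. The result is a torsor over $C_g[t_0,t]$ whose restriction to $t=0$ is $E(t_0)$. Milnor patching extends it to
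$$
C[t_0]\times_{C_g[t_0]}C_g[t_0,t]=\varinjlim\nolimits_N C[t_0,t/g^N],
$$
and the extension equals $E(t_0+t/f)$ where $f$ is invertible. Hence, for some $N\ge1$, the torsor $E(t_0+g^Nt/f)$ extends to $C[t_0,t]$.

Write $g^N=qf+h$ with $\deg h<\deg f$, and substitute $t_0=-qt$. Then $E(ht/f)$ extends to $C[t]$. Since $h/f$ vanishes at $s=\infty$, it extends further to a torsor over $\PP^1_{A[t]}$ that is trivial at infinity. By Theorem~\ref{thm:CF}, $E$ is trivial over $C_{fh}[t]$.

The reduction of $h$ modulo the maximal ideal is nonzero. If the residue field is infinite, we specialize $s$. Otherwise $C_{fh}$ maps to $C/(f_1)$ for a monic $f_1$ of large degree with irreducible reduction. We repeat the argument with $f_1$ and $g=h=1$, and put $s=0$.
\end{proof}

We use spaces and animated (simplicial commutative) rings, with homotopy limits and colimits. From now on tensor products and quotients by a single element are derived. A functor is \emph{finitary} if it preserves filtered colimits. For a finitary functor $\cF$ from rings to spaces, $\cF_\cdh$ is its cdh sheafification on schemes of finite type over $\ZZ$, extended by continuity. It is evaluated on an animated ring $A$ through $\pi_0A$.

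\begin{thm}\label{thm:cdh}\cite[\S2.1, Theorems A and B]{EHIK}
The functor $\cF_\cdh$ is a finitary cdh sheaf that agrees with $\cF$ on henselian valuation rings. A map that is an equivalence on these rings becomes an equivalence after sheafification. If
$$
\cF(V)\simeq\cF(V_\fp)\times_{\cF(k(\fp))}\cF(V/\fp)
$$
for every prime $\fp$ of every henselian valuation ring $V$, then $\cF_\cdh$ takes Milnor squares to cartesian squares.
\end{thm}

We need two more facts. First, $\cO_\cdh(A)=A$ for a seminormal Noetherian ring $A$, since the graph of a section is finite, bijective and residually trivial over $\Spec A$; see~\cite{HK}. Second, a sheaf of spaces with contractible stalks on a finite-dimensional spectral space has contractible sections~\cite[Theorem 3.12]{CM}.

\section{A vanishing theorem}\label{sec:van}

A \emph{scale} is a monoid $M$, a filtered union of monoids $\NN^a\times\ZZ^b$, together with a homomorphism $v\colon M\to\mathbb R_{\ge0}$ with dense image such that $\gamma\mid\delta$ if and only if $v(\gamma)\le v(\delta)$. The letter $\eps$ always denotes an element of $M$ with $v(\eps)>0$. These elements generate a flat idempotent ideal $N$ of $O=\ZZ[M]$. Put $A/N=A\otimes_OO/N=\varinjlim A/\eps$. A map of animated $O$-algebras is an \emph{almost isomorphism} if $N$ kills its kernels and cokernels on homotopy groups, or equivalently if $N\otimes_O-$ makes it invertible. We write $\approx$ for a chain of such maps.

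A functor $\Phi$ from animated $R$-algebras to spaces is \emph{excisive} if it is a finitary Zariski sheaf and takes the following squares to cartesian squares.
\begin{enumerate}
\item[(E1)] The square formed by $\Spec\ZZ[a,b]$, its origin, the blow-up of the origin and the exceptional divisor, after base change along any $\ZZ[a,b]\to A$.
\item[(E2)] The square $A$, $A_y$, $A/I$, $(A/I)_y$, where $A$ is an ordinary ring and $y\in A$ acts bijectively on the ideal $I$.
\item[(E3)] The square $A$, $A'$, $A/N$, $A'/N$, for any scale $M$ and any almost isomorphism $A\to A'$ of animated $R[M]$-algebras.
\end{enumerate}
A ring or a scheme is \emph{acyclic} if the value of $\Phi$ on it is contractible.

\begin{thm}\label{thm:van}
Let $R$ be a countable regular local ring, and let $\Phi$ be excisive. If all valuation rings of rank $\le1$ over $R$ are acyclic, then $R$ is acyclic.
\end{thm}

The proof is by induction on $d=\dim R$. Throughout this section we may therefore assume that countable regular $R$-algebras of dimension $<d$ are acyclic. An \emph{overring} is a ring between $R$ and $\Frac R$. It has dimension $\le d$, so it is acyclic if its local rings are.

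A \emph{class} in a space is a map from a sphere $S^n$, $n\ge-1$. It is \emph{essential} if it does not extend to the ball. A space without essential classes is contractible. A class that is essential at every stage of a filtered system is essential in the colimit.

\begin{lem}\label{lem:curve}
Let $\cF$ be a finitary Zariski sheaf, $Y$ a quasi-compact separated derived scheme, and $Y_0\subset Y$ a closed subscheme with quasi-compact complement. Assume that $\cF$ is contractible on all quasi-compact opens of $Y\setminus Y_0$. Let $p\colon Y_0\to C$ be a morphism to a curve over a field, and assume that the sheaf $W\mapsto\cF(Y\setminus p^{-1}(C\setminus W))$ has contractible stalks at the generic points of $C$. Then an essential class in $\cF(Y)$ stays essential in the stalk at some closed point of $C$.
\end{lem}
\begin{proof}
Otherwise the class is null-homotopic near every point. Choose a null-homotopy on a dense open $W$, and another one near a point $c\notin W$. They agree near the generic points. Hence, after shrinking the neighbourhood of $c$, they agree on the overlap and glue over $W\cup\{c\}$. Finitely many such steps cover $C$.
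\end{proof}

In this situation, by Mayer--Vietoris, the value of $\cF$ on an open of $Y$ depends only on its intersection with $Y_0$. So the stalk at $c$ is the value of $\cF$ on the ring obtained from an affine open of $Y$, lying over a neighbourhood of $c$, by inverting all lifts of functions that do not vanish at $c$.

For the next three lemmas, fix a scale $M$ and an overring $A_0$ with a homomorphism $M\to A_0\setminus\{0\}$ such that $A_0/N$ is acyclic. For an animated $A_0$-algebra $A$ put
$$
\Psi(A)=\Phi(A)\times_{\Phi(A/N)}\Phi(A_0/N).
$$
This functor is excisive and inverts almost isomorphisms. It is contractible on $A_0/N$-algebras, and it agrees with $\Phi$ on $A_0$ and on $A_0[1/M]$-algebras.

For a finite set $F=\{0<v(\gamma_1)<\ldots<v(\gamma_n)\}$, let $\cY_F$ be the $O[x]$-scheme glued from the spectra of
$$
O[x,\gamma_1/x],\quad O[x/\gamma_1,\gamma_2/x],\quad\ldots,\quad O[x/\gamma_{n-1},\gamma_n/x],\quad O[x/\gamma_n].
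$$

\begin{lem}\label{lem:inj}
For every animated $A_0[x]$-algebra $A$, essential classes in $\Psi(A)$ stay essential on $Y_F=\cY_F\otimes_{O[x]}A$.
\end{lem}
\begin{proof}
The null-homotopies of a given class form an excisive functor $\cN$, contractible on $A/N$-algebras. Suppose that $h\in\cN(Y_F)$. By continuity, for some $\eps$ there is $h'\in\cN(A/\eps)$ that agrees with $h$ on $Y_F/\eps$.

Put $\gamma_0=1$ and $e_i=\gamma_i/\gamma_{i-1}$. Subdividing the intervals of $F$ from right to left, we may assume that $e_1\mid e_2\mid\ldots\mid e_n\mid\eps$. The scheme $\cY_F=\cY_n$ is the top of a tower in which $\cY_i$ is the blow-up of $\cY_{i-1}$ along $(x/\gamma_{i-1},e_i)$. Let $D_i=\PP^1_{O/e_i}$ be the exceptional divisor. As $e_i\mid e_{i+1}$, the next centre cuts out a Cartier divisor on $D_i$. So $D_i$ lifts to $\cY_{i+1}$, where it misses all later centres. Thus each $D_i$ lifts to $\cY_n/\eps$.

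Now base change to $A$. On each $D_i$ the section $h$ agrees with $h'$, and so it is pulled back from the $i$th centre. By (E1) it descends to $Y_{n-1}$. The descended section has the same restrictions to $D_1,\ldots,D_{n-1}$, so we can continue. Hence $\cN(A)\ne\emptyset$.
\end{proof}

An \emph{$M$-ring} is an ordinary $O$-algebra $B$ on which $M$ acts injectively. For $f\in B[1/M]$ put
$$
w_B(f)=\sup\{v(\gamma):\gamma\in M^\gp,\ f\in\gamma B\}.
$$
The ring $B^\circ=\{w_B\ge0\}$ is almost isomorphic to $B$. We say that $B$ is
\begin{itemize}
\item \emph{multiplicative} if $w_B(1)=0$ and $w_B(fg)=w_B(f)+w_B(g)$;
\item \emph{Zariskian} if it equals its Zariskization $(1+NB)^{-1}B$;
\item \emph{pointlike} if it is nonzero and Zariskian, and $\delta\in fB$ whenever $\delta\in M^\gp$ and $v(\delta)>w_B(f)$.
\end{itemize}
A Zariskian $M$-ring is pointlike exactly when it is multiplicative and all elements outside $\fq=\{w_B=\infty\}$ are units of $B[1/M]$. In that case $B^\circ/\fq$ is a valuation ring of rank one whose maximal ideal is generated by $N$.

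\begin{lem}\label{lem:transfer}
Let $B$, $B'$ be $M$-rings with $B/\eps\approx B'/\eps$. If $B$ is multiplicative, so is $B'$. If $B$ is pointlike and $B'$ is Zariskian, then $B'$ is pointlike.
\end{lem}
\begin{proof}
The nonunital algebra $NB/\eps NB$ is the same for $B$ and $B'$, and the class of $f$ in it determines $\min(w_B(f),v(\eps))$. Multiplication by $M^\gp$ makes finite values of $w_B$ positive and arbitrarily small. Hence multiplicativity can be tested in this algebra. In the same way, the last condition defining pointlike rings says that $\delta\in fNB$ whenever $0<w_B(f)<v(\delta)<v(\eps)$. In a Zariskian ring this follows from $\delta\in fNB+\eps NB$.
\end{proof}

An overring $A\supset A_0$ is \emph{admissible} if the local rings of $A[1/M]$ are acyclic. For $c>0$ let $I_c=\{w_A\ge c\}$. A \emph{chart} of precision $c$ for $A$ over an $M$-ring $B$ is an $O$-algebra map
$$
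\theta\colon B[y_1,\ldots,y_m]\to A/I_c
$$
that induces almost isomorphisms $S^{-1}B[\by]/\eps\to A/\eps$ for $v(\eps)<c$. Here $S$ is a multiplicative set, which may always be enlarged to the preimage of the units.

\begin{lem}\label{lem:dense}
If an admissible ring $A$ has a chart over a countable pointlike ring $B$, then $\Psi(A)$ is contractible.
\end{lem}
\begin{proof}
We use induction on the number $m$ of variables. We may assume that $NA\ne A$.

Let $m=0$. Then $w_B$ vanishes on $S$, so $B\subset S^{-1}B\subset B^\circ$ and $A/\eps\approx B/\eps$. Zariskization does not change $\Psi(A)$, so by Lemma~\ref{lem:transfer} we may assume that $A$ is pointlike. Then $A^\circ$ is acyclic by (E2) with $I=\fq$, and $A^\circ/N$ is a field. Hence $\Psi(A)\simeq\Psi(A^\circ)$ is contractible.

Let $m>0$. Denote the first variable by $z$ and the others by $\by$. Suppose that $s$ is an essential class in $\Psi(A)$.

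\emph{Step 1: a maximal chart.} Put $V=B^\circ/\fq$, with fraction field $K$ and residue field $k$. The map $\theta$ kills $\fq$. If $0<v(\delta)\le c/4$, then $h\mapsto\theta(\delta h)/\delta$ is a chart of precision $c/2$ for $A^\circ$ over $V$. So we may assume that the given chart is over $V$.

Enumerate $K(z)=\{f_1,f_2,\ldots\}$, and for a subring $B\subset K(z)$ put
$$
c(B)=c-\sum\nolimits_{f_i\in B}2^{-i-1}c\ \ge\ c/2.
$$
Consider triples consisting of a multiplicative Zariskian ring $V[z]\subset B\subset K(z)$, an admissible ring containing $A$ on which $s$ is essential, and a chart for it over $B$ in the variables $\by$, of precision $c(B)$. The Zariskization of $V[z]$ gives one such triple. Order the triples by inclusions compatible with the charts. Unions of chains are again triples, so there is a maximal triple. We denote it by $(B,A,\theta)$. By induction $B$ is not pointlike. We shall construct a larger triple.

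\emph{Step 2: a key polynomial.} The ring $B[1/M]$ is a localization of $K[z]$. It is not a field, since $B$ is not pointlike. Also $\fq=0$: otherwise $\fq$ would be a maximal ideal of $B[1/M]$ lying in the radical of $B$, and $B$ would be pointlike.

Let $g\in K[z]$ be a nonzero non-unit of $B[1/M]$ of least degree, and let $\bar B$ be the image of $B$ in the field $L=K[z]/(g)$. Every element of $L^\times$ is represented by a polynomial $u$ of smaller degree, hence by a unit of $B[1/M]$. Since $\delta/u\in B$ for $v(\delta)>w_B(u)$, the ring $\bar B$ is pointlike.

Fix $\gamma_*\in M^\gp$ with $v(\gamma_*)>w_B(g)$. Neither $g/\gamma_*$ nor $\gamma_*/g$ lies in $B$. So there is $0<\eta<c(B)$ such that adjoining either of them lowers $c(B)$ by at least $\eta$. Multiply $g$ and $\gamma_*$ by the same element of $M^\gp$ to achieve
$$
0<r:=w_B(g)<\eta.
$$
Let $a\in A$ be a nonzero lift of $\theta(g)$, and put $U=O[Z/\alpha:\alpha\in M,\ v(\alpha)<r]$. Map $U$ to $B$ by $Z\mapsto g$ and to $A$ by $Z\mapsto a$. These maps are compatible with $\theta$ modulo $I_{c'}$, where $c'=c(B)-r$. By multiplicativity, $N\cdot\ker(B\to\bar B)\subset\bigcup_\alpha(g/\alpha)B$. Thus, for the map $U\to O$ given by $Z\mapsto0$,
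\begin{equation}\label{eq:Bbar}
B\otimes_UO=\varinjlim\nolimits_\alpha B/(g/\alpha)\approx\bar B.
\end{equation}

\emph{Step 3: circles and the disc.} For $r\le\rho\le v(\gamma_*)$, let $U_\rho$ be the ring spanned by the monomials $\gamma Z^i$ with $\gamma\in M^\gp$, $i\in\ZZ$ and $v(\gamma)+i\rho\ge0$. Let $U'$ be some $U_\rho$ or $O[Z/\gamma_*]$. Denote by $B(U')\subset K(z)$ and $A(U')\subset\Frac R$ the images of $B\otimes_UU'$ and $A\otimes_UU'$. We claim that these tensor products are almost isomorphic to their images, that $B(U')$ is multiplicative, and that $\theta$ extends to a chart of precision $c'$ for the admissible ring $A(U')$ over $B(U')$.

We use the following remark. If $C[1/M]$ is discrete and $N$ kills $\pi_i(C/\eps)$ for $i>0$, then $C$ is almost isomorphic to its image in $C[1/M]$. Indeed, $N$ then kills the $\eps$-torsion of all $\pi_iC$, and hence their $\eps$-power torsion.

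The module $NU_r$ is the filtered union of the free $U$-modules $U\delta Z^{-i}$ with $i\ge0$ and $v(\delta)>ir$. Hence $B\otimes_UNU_r=\bigcup\delta g^{-i}B$. This proves the claims about $B$ for $U'=U_r$, with $w(h/g^i)=w_B(h)-ir$. For any other $U'$ and small $v(\eps)$, the map $U\to U'/\eps$ kills all $Z/\alpha$. So~\eqref{eq:Bbar} gives
\begin{equation}\label{eq:gauss}
(B\otimes_UU')/\eps\approx(\bar B\otimes_OU')/\eps.
\end{equation}
As $U'$ is $O$-flat, $\bar B\otimes_OU'$ is an $M$-ring, and its function $w$ is a Gauss valuation. The remark and Lemma~\ref{lem:transfer} now give the claims about $B$.

For $v(\eps)<c'$, the ring $(A\otimes_UU')/\eps$ is almost isomorphic to a localization of $(B\otimes_UU')[\by]/\eps$. So the remark applies to $A\otimes_UU'$ as well. Finally, $\theta$ extends to a map $\pi_0(B\otimes_UU')[\by]\to A(U')/I_{c'}$. It factors through $B(U')[\by]$, because $N$ kills no nonzero element of the target. This is the required chart.

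\emph{Step 4: localizing the class.} Let $F$ be a finite subset of $v(M)\cap(r,v(\gamma_*)]$ containing $v(\gamma_*)$, and let $v(\gamma_1)<\ldots<v(\gamma_n)$ be its elements. Glue a $U$-scheme $\cY$ from the pieces
$$
U[\gamma_1/Z],\quad O[Z/\gamma_1,\gamma_2/Z],\quad\ldots,\quad O[Z/\gamma_*].
$$
It is the limit over $\alpha$ of the schemes of Lemma~\ref{lem:inj} with $x=Z/\alpha$. So $s$ is essential on $Y=\cY\otimes_UA$. By means of $\theta$, the closed subscheme of $Y$ defined by $N$ maps to $C=\cY\otimes_Ok$. This is a chain of projective lines with coordinates $T=Z/\gamma_i$.

The stalk of Lemma~\ref{lem:curve} at the generic point of such a line is the value of $\Psi$ on a localization of $A(U_\rho)$, where $\rho=v(\gamma_i)$. By Step 3 this localization has a chart, in $m-1$ variables, over the ring $B'$ obtained from $B(U_\rho)$ by inverting the primitive polynomials of $V[T]$ and passing to the Zariskization. The residue field of $L$ is finite over $k$. Hence, by~\eqref{eq:gauss}, $B'/\eps$ is almost isomorphic to the reduction modulo $\eps$ of the Gauss valuation ring of $L(T)$. So $B'$ is pointlike, and the stalk is contractible by induction.

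By Lemma~\ref{lem:curve}, the class $s$ is essential on the base change of one of the pieces of $\cY$. As $F$ grows, the pieces with this property form an inverse system of nonempty finite sets. Choose a compatible family, and let $U''$ be the union of its rings. Either $U''=O[Z/\gamma_*]$, or the corresponding intervals shrink to a point $\rho$ and $NU_\rho\subset U''\subset U_\rho$. Thus $s$ is essential on $A(U')$ for some $U'$ as in Step 3.

The Zariskization $B''$ of $B(U')$ contains $g/\gamma_*$ or $\gamma_*/g$, so $c(B'')\le c(B)-\eta<c'$. By Step 3 we obtain a strictly larger triple, a contradiction.
\end{proof}

\begin{lem}\label{lem:discrete}
Let $A$ be an overring and $0\ne\varpi\in A$. Assume that the local rings of $A_\varpi$ are acyclic, and that $A/\varpi$ is a localization of a polynomial ring in $m<d$ variables over a field $k$. Then all local rings of $A$ are acyclic.
\end{lem}
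\begin{proof}
We may assume that $A$ is local and $\varpi$ is not a unit. If $m=0$, then $A/\bigcap\varpi^nA$ is a discrete valuation ring, and (E2) applies.

Let $m>0$, argue by induction, and suppose that $s$ is an essential class in $\Phi(A)$. Name the variables $z,\by$. Let $B_1$ be the local ring of the polynomial ring $k[\varpi,z]$ at the prime lying under the maximal ideal of $A/\varpi$. It has dimension $2$, for otherwise the inductive hypothesis applies over $k(z)$.

We construct overrings $A_i$, two-dimensional regular local rings $B_i$ with residue fields $k_i$, and monoids $M_i=a^\NN b^\NN\times\ZZ^e$ that contain $\varpi$ and map to both rings, such that:
\begin{itemize}
\item $a,b$ are regular parameters of $B_i$;
\item $A_i/\varpi$ is a localization of $B_i[\by]/\varpi$ as a $\ZZ[M_i]$-algebra;
\item $s$ is essential on $A_i$, and the local rings of $A_i$ outside $V(a,b)$ are acyclic.
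\end{itemize}
For $i=1$ take $A_1=A$ and $a=\varpi$, and lift a second parameter $b$ to $A$. The acyclicity holds by induction on $m$.

Given these data, let $Z$ be the Koszul algebra of $a,b$ over $A_i$. By the second condition, $Z\oplus Z[1]\simeq Z/\varpi$ has no homotopy above degree $1$. So $Z$ is discrete and is a localization of $k_i[\by]$. Both $Z$ and $\PP^1_Z$ are regular of dimension $<d$. By (E1), $s$ is essential on the blow-up of $(a,b)$.

Apply Lemma~\ref{lem:curve} to $\PP^1_Z\to\PP^1_{k_i}$. The generic stalk is contractible by induction on $m$, so $s$ is essential in the stalk at a closed point $c$. Let $A_{i+1}$ be the ring computing this stalk, and let $B_{i+1}$ be the quadratic transform of $B_i$ at $c$. For $c=0,\infty$ the new parameters are $(a,b/a)$ and $(a/b,b)$. For any other $c$, we adjoin $(b/a)^{\pm1}$ to the monoid, keep $a$, and adjoin a new second parameter, lifted to $A_{i+1}$. The three conditions persist.

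Let $A_\infty$, $V$, $M$ be the unions of the $A_i$, $B_i$, $M_i$. Then $s$ is essential on $A_\infty$, and the local rings of $A_\infty[1/\mu]$ are acyclic for each non-unit $\mu\in M$. By~\cite[Lemma 12 and Theorem 1]{Ab}, $V$ is a valuation ring, and either its maximal ideal is principal or $V$ is non-discrete of rank one. The maximal ideal is generated by the non-units of $M$. If one such element $\mu$ generates it, then $A_\infty/\mu$ is a localization of $(V/\mu)[\by]$, and $A_\infty$ is acyclic by induction on $m$.

Otherwise $M$ is a scale for the valuation of $V$, since divisibility of monomials in $B_i$ is divisibility in $M_i$. The ring $A_\infty/N$ is regular of dimension $<d$, and $A_\infty$ has a chart over $V$. By Lemma~\ref{lem:dense} with $A_0=A_\infty$, the ring $A_\infty$ is acyclic. In both cases we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:van}]
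We may assume that $d\ge2$. Suppose that $s$ is an essential class in $\Phi(R)$, and let $k$ be the residue field. For $j=d,\ldots,1$ we find a regular local overring $R_j$ of dimension $d$ on which $s$ is essential, and a part $x_1,\ldots,x_j$ of its regular parameters, such that $R_j/(x_1,\ldots,x_j)$ is a localization of a polynomial ring over $k$ in $d-j$ variables.

Take $R_d=R$. Given $R_j$, blow up $(x_{j-1},x_j)$. The centre and the exceptional divisor are regular of dimension $<d$, and so are all local rings of the blow-up at non-closed points. By (E1) and Lemma~\ref{lem:curve}, $s$ is essential at a closed point. Its local ring is $R_{j-1}$, and the exceptional parameter replaces $x_{j-1},x_j$. Finally, $R_1$ is acyclic by Lemma~\ref{lem:discrete}, a contradiction.
\end{proof}

\section{The case of regular rings}

Until Theorem~\ref{thm:one}, $G$ is a simply connected Chevalley group over $\ZZ$. Put
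$$
X(A)=\ker\bigl(G(A[t])\xrightarrow{t=0}G(A)\bigr),\qquad\cH=(BX)_\cdh.
$$
Let $\cB(A)$ be the groupoid of $G$-torsors over $A[t]$ trivialized at $t=0$. The component of the trivial object is $BX(A)$. By~\cite{RR} and Theorem~\ref{thm:GL},
\begin{equation}\label{eq:smooth}
\cB(S)=BX(S)\quad\text{for every smooth $\ZZ$-algebra }S.
\end{equation}
Let $LX$ be the left Kan extension of $X$ from polynomial $\ZZ$-algebras to animated rings. It preserves sifted colimits. Put $\cL=BLX$. The space $\cL(A)$ is connected for every $A$.

\begin{thm}\label{thm:reg}
For every regular ring $R$ of finite dimension, the map $\cL(R)\to\cH(R)$ is an equivalence.
\end{thm}

Call a square of groups $H\to H_1,H_2\to H_{12}$ \emph{exact} if the square of classifying spaces is cartesian. Equivalently, the map from the bar construction $H_1\times^HH_2$ to $H_{12}$ is an equivalence. For ordinary groups this means that $H=H_1\times_{H_{12}}H_2$ and $H_{12}=H_1H_2$. Sifted colimits preserve exact squares and, in particular, short exact sequences.

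Let $S$ be smooth over $\ZZ$, and let $S\to S'$ be a flat map of Noetherian rings with $S/f=S'/f$. Patching and~\eqref{eq:smooth} show that
\begin{equation}\label{eq:patch}
\text{the square }X(S),\ X(S'),\ X(S_f),\ X(S'_f)\text{ is exact.}
\end{equation}

\begin{lem}\label{lem:good}
The functor $\cL$ is a Zariski sheaf on affine schemes, and $LX(S)\simeq X(S)$ for every ind-smooth $\ZZ$-algebra $S$.
\end{lem}
\begin{proof}
The multiplicative monoid of $A$ acts on $X(A)$ and on $LX(A)$ by the dilations $t\mapsto at$. Let $Q$ be a polynomial ring and $f\in Q$. For an animated $Q$-algebra $A$, let $X_f(A)$ be the colimit of $LX(A)$ under iterated dilation by $f$. Clearing denominators gives $X_f(A)=X(A_f)$ when $A$ is polynomial over $Q$. So $LX(A)\to X_f(A)$ factors naturally through a map $\beta_A\colon LX(A_f)\to X_f(A)$, and $\beta_A$ is an equivalence if $f$ is a unit of $A$. By naturality for $Q\to Q_f$, the map $\beta_Q\colon LX(Q_f)\to X(Q_f)$ has a left inverse. It is also surjective, because $x(t)$ is the value of $x(f^Nyt)\in X(Q[y])$ at $y=f^{-N}$. Hence it is an equivalence.

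Now~\eqref{eq:patch} shows that $LX$ takes $A$, $A_f$, $A_{1-f}$, $A_{f(1-f)}$ to an exact square when $A$ is polynomial over $\ZZ[f]$, and hence always. Such coverings generate the Zariski topology, so $\cL$ is a sheaf.

The second assertion is therefore local. We may assume that $S=Q/f$ is a smooth hypersurface, where $Q$ is now a localization of a polynomial ring at one element. For a ring $C$ with an element $f$, let $C[y_\bullet]$ be the bar resolution of $C/f=C\otimes_{\ZZ[y]}\ZZ$, and put $F(C)=|X(C[y_\bullet])|$. Then $F(Q)=LX(S)$, while $F(S[f])=X(S)$ by an extra degeneracy. If $f$ is a unit of $C$, then $0$ and $1$ are homotopic in $C[y_\bullet]$, and dilation contracts $F(C)$. By smoothness, the $f$-adic completion of $Q$ is $S[[f]]$. Applying~\eqref{eq:patch} in each simplicial degree, we get $F(Q)\simeq F(S[[f]])\simeq F(S[f])$ over $X(S)$.
\end{proof}

\begin{lem}\label{lem:exc}
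The functors $\cL$ and $\cL_\cdh$ are excisive.
\end{lem}
\begin{proof}
We begin with $\cL$.

(E1). Let $S$ be polynomial over $\ZZ[a,b]$. Let $Y=Y_1\cup Y_2$ be the standard covering of the blow-up, $D$ the exceptional divisor and $Z$ the centre. Let $X'$, $X'_1$, $X'_2$, $X'_{12}$ be the kernels of restriction to $Z$ or $D$ in the values of $X$ on $S$, $Y_1$, $Y_2$, $Y_1\cap Y_2$. These restriction maps are split surjective, and all the rings involved are smooth. Passing to sifted colimits, we see that it suffices to prove that the square of kernels is exact. It is cartesian, since $\cO(Y)=S$ and $\cO(D)=\cO(Z)$.

An element of $X'_{12}$ defines a torsor over $Y\times\mathbb A^1$, compatibly trivialized along $D$ and at $t=0$. Embed $G$ in some $GL_l$. Since $H^1(D,\cO(n))=0$ for $n\ge0$, a basis of the associated vector bundle along $D$ lifts to all infinitesimal neighbourhoods. By the theorem on formal functions, the bundle descends to $S[t]$. As $GL_l/G$ is affine, the torsor descends too, along with its trivializations. It is trivial in $\cB(S)$ by~\eqref{eq:smooth}, and the trivialization can be matched with the one on $Z$ because $X(S)\to X(Z)$ is onto. Hence $X'_{12}=X'_1X'_2$.

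(E2). For a surjection $A\to A'$ of animated $\ZZ[y]$-algebras put $A^\sharp=A'\times_{A'_y}A_y$. This construction preserves sifted colimits, and $A^\sharp=A$ in the situation of (E2). So it suffices to treat the square $A^\sharp$, $A_y$, $A'$, $A'_y$ for the generating surjections $\ZZ[y,\bx,\bg]\to\ZZ[y,\bx]$. There $A^\sharp=\bigcup_n\ZZ[y,\bx,\bg/y^n]$, so all four rings are ind-smooth. The square is exact because $X$ preserves fibre products and $A_y\to A'_y$ has a section.

(E3). Argue in the same way with $A^\sharp=A'\times_{A'/N}A/N$ and the generating maps $O[\bx]\to O[\bx,\bg]$. Here $A^\sharp=\bigcup_\eps O[\bx,\eps\bg]$. The rings $O$ and $O/N=\ZZ[M^\times]$ are ind-smooth, and $O\to O/N$ has a section.

We turn to $\cL_\cdh$. The square of valuation rings in Theorem~\ref{thm:cdh} is a filtered colimit of squares (E2), with $I=\fp$ and $y\notin\fp$. So $\cL_\cdh$ satisfies Milnor excision. On $\pi_0$, the square (E1) is an abstract blow-up square and (E2) is a Milnor square. The square (E3) becomes a Milnor square after dividing $\pi_0A$ by the square-zero ideal $N\pi_0A\cap\ker(\pi_0A\to\pi_0A')$.
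\end{proof}

\begin{lem}\label{lem:section}
The map $\cL_\cdh\to\cH$ has a section.
\end{lem}
\begin{proof}
Put $u=t^{-1}$. Each facet $\mathbf f$ of a fixed closed alcove gives a smooth affine parahoric model of $G$ over $\ZZ[u]$, whose affine flag variety $Fl_{\mathbf f}$ is ind-projective over $\ZZ$~\cite{Fa,Lo}. Glue this model with $G_{\ZZ[t]}$. Let $\cM_{\mathbf f}$ be the stack of torsors on $\PP^1$ under the resulting group, trivialized at $t=0$. It is a smooth algebraic stack with affine diagonal, see~\cite[Proposition 1]{He}. Any such stack is left Kan extended from smooth $\ZZ$-algebras~\cite[Proposition A.0.4]{EHKSY}.

On smooth algebras $\cL\simeq\cB$, by~\eqref{eq:smooth} and Lemma~\ref{lem:good}. Therefore the restriction map from $\cM=\operatorname{hocolim}_{\mathbf f}\cM_{\mathbf f}$ to $\cB$ factors as $\cM\to\cL\to BX\subset\cB$.

For a valuation ring $V$ with fraction field $K$, the fibre of $\cM(V)\to BX(V)$ is
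$$
\operatorname{hocolim}_{\mathbf f}Fl_{\mathbf f}(V)=\operatorname{hocolim}_{\mathbf f}Fl_{\mathbf f}(K).
$$
This is the Bruhat--Tits building of $G$ over $K((u))$, which is contractible. By Theorem~\ref{thm:cdh}, the composite $\cM_\cdh\to\cL_\cdh\to\cH$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
We first show that $\cL(R)\simeq\cL_\cdh(R)$. We may assume that $R$ is local. We may also assume that it is countable. Indeed, $R$ is the filtered union of its countable elementary subrings, and these are regular because $R$ is faithfully flat over them. The fibre $\Phi$ of $\cL\to\cL_\cdh$ over any point of $\cL_\cdh(R)$ is excisive, and it is contractible on henselian valuation rings.

Let $V$ be a valuation ring of rank one over $R$. Its henselization is a filtered colimit of local rings of algebras $V'=V[T]_{qh'}/(h)$, where $h=Tq-f$ is monic, $q(0)$ is a unit and $f\ne0$ is a non-unit. Treating $f$ and the coefficients of $q$ as variables, we see that $V$, $V'$, $V_f$, $V'_f$ is a base change of a Nisnevich square of smooth $\ZZ$-algebras. By~\eqref{eq:patch} and Lemma~\ref{lem:good}, $\cL$ takes it to a cartesian square, and hence so does $\Phi$. Since $V_f$ and $V'_f$ are products of fields, it follows that $\Phi(V)\simeq\Phi(V^h)$ is contractible. Now Theorem~\ref{thm:van} shows that $\Phi(R)$ is contractible.

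By Lemma~\ref{lem:section}, $\cH(R)$ is thus a retract of $\cL(R)$, and in particular connected. Since $\cO_\cdh(R)=R$, we get $\cH(R)=BX(R)$. So on polynomial rings $\cL$, $\cL_\cdh$ and $\cH$ all agree. Hence the canonical map $\cL\to\cL_\cdh$ and the composite $\cL\to\cH\to\cL_\cdh$ are homotopic on polynomial rings, and therefore everywhere. Thus $\cL(R)\to\cH(R)$ also has a left inverse.
\end{proof}

\section{The case of one variable}

For a closed subscheme $Z\subset Y$, let $\cH(Y,Z)$ be the fibre of $\cH(Y)\to\cH(Z)$ over the trivial object. We denote toric boundaries by $\partial$.

\begin{thm}\label{thm:toric}
If $A$ is a transversal $\ZZ[P_\sigma]$-algebra of finite dimension, then $\cH(A,\partial)$ is connected.
\end{thm}

A \emph{cut} of a cone $\tau$ is its decomposition $\tau_+\cup\tau_-$ by a rational linear form that takes both signs on $\tau$. Put $\tau_0=\tau_+\cap\tau_-$. Every subcone of $\tau$ of the same dimension is obtained by successive cuts.

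Fix a polynomial ring $S$ over $\ZZ$. The ideal of the reduced boundary of $S[P_\tau]$ is spanned by the lattice points that are positive on $\tau\setminus0$. Let $X_\tau(S)$ be the kernel of the restriction of $X(S[P_\tau])$ to this boundary. A \emph{rigidified torsor} on a toric $S$-scheme $Y$ is a $G$-torsor over $Y\times\mathbb A^1$ with compatible trivializations at $t=0$ and along the reduced boundary. Thus $X_\tau(S)$ is the automorphism group of the trivial rigidified torsor on $\Spec S[P_\tau]$.

\begin{lem}\label{lem:cutdescent}
Let $Y\to\Spec S[P_\tau]$ be the proper morphism defined by a cut. Then pullback is an equivalence on rigidified torsors.
\end{lem}
\begin{proof}
By convexity, a linear form that is nonnegative on $\tau_0$ is nonnegative on $\tau_+$ or on $\tau_-$. The same holds for positivity away from $0$. Fix a lattice point $u_0$ that is positive on $\tau\setminus0$. For $c\ge0$ let $J_c\subset\cO_Y$ be spanned, on each cone, by the lattice points $u$ such that $u-cu_0$ is positive away from $0$. The \v Cech complex of the two pieces shows that $H^1(Y,J_c)=0$. As $J_0$ is the ideal of the boundary, the global functions on $Y$ and on its boundary are the same as on $\Spec S[P_\tau]$ and on its boundary. This gives full faithfulness.

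By finite generation, $J_0=J_e$ for some $e>0$. So $J_c/J_{c+e}$ is a module on the boundary, and its $H^1$ vanishes because $Y$ is covered by two affines. The $J_c$ are cofinal with the powers of $J_0$. Hence a basis of a vector bundle on $Y\times\mathbb A^1$ along the boundary lifts to all its infinitesimal neighbourhoods. Off the boundary our morphism is an isomorphism. So the bundle descends by the theorem on formal functions, and torsors descend as in Lemma~\ref{lem:exc}.
\end{proof}

\begin{lem}\label{lem:cutexact}
For every cut, the square $X_\tau(S)$, $X_{\tau_+}(S)$, $X_{\tau_-}(S)$, $X_{\tau_0}(S)$ is exact.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:cutdescent}, it suffices to show that rigidified torsors on $\Spec S[P_\tau]$ are trivial for all $\tau$.

Let $\tau$ be smooth, with boundary $x_1\cdots x_a=0$. Restriction of $X$ to the boundary is surjective: use the retractions onto $x_1=0,\ldots,x_a=0$ in turn. So the claim follows from~\eqref{eq:smooth}.

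In general we use induction on $\dim\tau$. Every cone lies in a smooth cone of the same dimension, so it suffices to pass from a cone $\tau$ to the half $\tau_+$ of a cut. A rigidified torsor on the piece $\tau_+$ is trivial on $\tau_0$ by induction. Glue it with the trivial one on $\tau_-$. The result descends to $\tau$ by Lemma~\ref{lem:cutdescent}, and is therefore trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
For a subcone $\tau\subset\sigma$ put $A_\tau=A\otimes_{\ZZ[P_\sigma]}\ZZ[P_\tau]$. Extend the functor $S[P_\sigma]\mapsto X_\tau(S)$ by sifted colimits to a functor $LX_\tau$ on animated $\ZZ[P_\sigma]$-algebras. There are natural maps
$$
\kappa_\tau\colon BLX_\tau(A)\to\cH(A_\tau,\partial).
$$
Their sources are connected, so it suffices to show that they are equivalences.

Let $\tau$ be smooth, with boundary $x_1\cdots x_a=0$. Each orbit of $\Spec\ZZ[P_\tau]$ is smooth over an orbit of $\Spec\ZZ[P_\sigma]$. So at any point of $A_\tau$, the derived quotient by those $x_i$ that vanish there is an ordinary regular ring. By Nakayama's lemma, $A_\tau$ and its quotients by subsets of the $x_i$ are ordinary regular rings.

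Let $C$ be a quotient of $S[P_\tau]$ by some of the $x_i$ with $i>j$, and put $X^j(C)=\ker(X(C)\to X(C/x_1\cdots x_j))$. There are split exact sequences
$$
1\to X^j(C)\to X^{j-1}(C)\to X^{j-1}(C/x_j)\to1.
$$
Their extensions by sifted colimits give fibre sequences of classifying spaces. The relative values of $\cH$ satisfy the same fibre sequences, by descent for closed coverings. For $j=0$ the comparison is an equivalence by Lemma~\ref{lem:good} and Theorem~\ref{thm:reg}. By induction on $j$, so is $\kappa_\tau$.

For arbitrary $\tau$ we use induction on the dimension. Both sides of $\kappa$ take a cut to a cartesian square: the source by Lemma~\ref{lem:cutexact}, and the target by cdh descent. By induction $\kappa_{\tau_0}$ is an equivalence of connected spaces. Over this space, the fibre for $\tau$ is the product of the fibres for $\tau_+$ and $\tau_-$. So $\kappa_\tau$ is an equivalence if and only if both $\kappa_{\tau_+}$ and $\kappa_{\tau_-}$ are.

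The forward implication settles all cones contained in a smooth subcone of $\sigma$ of the same dimension. For any other $\tau$, choose a smooth subdivision and cut $\tau$ by the hyperplanes spanned by its walls. The pieces are cones of the previous kind, and the backward implication finishes the proof.
\end{proof}

\begin{thm}\label{thm:one}
Theorem~\ref{thm:fibres} holds for $n=1$.
\end{thm}
\begin{proof}
(i) By Lemma~\ref{lem:etale} for fields, $E$ is trivial over every $k(\fp)[t]$. By Quillen's principle and the same lemma, we may assume that $A$ is strictly henselian. Then $G$ is split, hence defined over $\ZZ$.

Define $X$ and $\cH$ for $G$ as before. For a valuation ring $V$, the map $G^{sc}\to G$ is bijective on the groups $X(V)$. This holds because $G/G^{der}$ is a split torus, the kernel of $G^{sc}\to G^{der}$ is a product of groups $\mu_n$, and $V[t]$ has only constant units and trivial Picard group. So $\cH$ is the same for $G$ and $G^{sc}$.

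Take $Z_j$ and $A_j$ as in the definition of a toroidal ring. By cdh descent $\cH(Z_j,Z_{j-1})\simeq\cH(A_j,\partial)$, which is connected by Theorem~\ref{thm:toric}. By induction on $j$, the space $\cH(A)$ is connected.

Fix a trivialization of $E$ at $t=0$, and let $T$ be the functor of sections of $E$ extending it. By Theorem~\ref{thm:GL}, $T(V)\ne\emptyset$ for every valuation ring $V$ over $A$. So $T_\cdh$ is an $X_\cdh$-torsor, that is, a point of $\cH(A)$. Hence $T_\cdh(A)\ne\emptyset$. Bounding the degree in $t$ exhibits $T$ as a union of affine $A$-schemes of finite type. Since $\cO_\cdh(A)=A$, we get $T(A)\ne\emptyset$.

(ii) We verify the hypothesis of (i) at a prime $\fp$. After passing to an \'etale neighbourhood, $A$ is transversal and $\fp$ lies over the orbit of a face $\sigma'$ of $\sigma$. Choose a smooth cone $\tau\subset\sigma'$ of the same dimension. Its orbit maps isomorphically onto the orbit of $\sigma'$, so the regular ring $A_\tau$ has a point over $\fp$ with residue field $k(\fp)$. The local ring at this point has fraction field of characteristic $0$, and it is dominated by a valuation ring $V$ of that field with residue field $k(\fp)$. By~\cite{RR} and Theorem~\ref{thm:GL}, $E$ is trivial over $V[t]$, and hence over $k(\fp)[t]$.
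\end{proof}

\section{The $n$-variable case}

\begin{proof}[Proof of Theorem~\ref{thm:fibres}]
We use induction on $n$. The ring $B=A[x_1,\ldots,x_{n-1}]$ is seminormal and toroidal, and it is log regular if $A$ is. By induction $E|_{x_n=0}$ is trivial. The hypothesis of (i) or (ii) passes to $B$, so Theorem~\ref{thm:one} applies to $E$ over $B[x_n]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Log regular rings are normal~\cite[4.1]{Ka}, so in either case $A$ is seminormal and toroidal. We must show that a Zariski-locally trivial torsor $E$ over $A[\bx]$ is extended. By Quillen's principle we may assume that $A$ is local, and then $E$ is trivial at $\bx=0$. By Theorem~\ref{thm:GL} for fields, $E$ is trivial over $k(\fp)[\bx]$ for every $\fp$. Hence $E$ is trivial by Theorem~\ref{thm:fibres}(i).
\end{proof}

\end{document}
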